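\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem{coroalph}[theoalph]{Corollary}
\newtheorem*{mainlemma}{Main Lemma}

\newcommand{\partn}[1]{{\smallskip \noindent \textbf{#1.}}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\oB}{\overline{B}}
\newcommand{\hH}{\widehat{H}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Crit}{Crit}

\begin{document}

\title[Existence of Lyapunov exponents]{On the existence of Lyapunov exponents for one-dimensional maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Lyapunov exponent exists at Lebesgue almost every point, for every~$C^{1+\alpha}$ map of the interval or the circle with non-flat critical points, and for every complex rational map.
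Up to a null set, it is negative only on the basins of attracting cycles, and positive only on the basins of absolutely continuous invariant measures.
Nothing is assumed about the number of critical points, their recurrence, or the Schwarzian derivative.
The proof rests on a lower bound for the size of the iterates of a connected set.
This bound also answers a question of Przytycki on backward stability.
\end{abstract}

\maketitle

\section{Introduction}

The Lyapunov exponent of a one-dimensional map~$f$ at a point~$x$ is the limit
$$ \chi(x) := \lim_{n \to + \infty} \frac{1}{n} \ln |Df^n(x)|, $$
taken in~$[-\infty, +\infty)$.
By the ergodic theorem, it exists almost everywhere with respect to each invariant probability measure.
The subject of this paper is its existence almost everywhere with respect to the Lebesgue measure.

The ergodic theorem does not decide this question.
There are quadratic maps whose time averages diverge at almost every point~\cite{HofKel90}.
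The exponent itself can fail to exist on a set of positive measure for surface diffeomorphisms~\cite{OttYor08,KirLiNakSom22}, and almost everywhere for complex exponential maps~\cite{Dob15}.
For unimodal maps with negative Schwarzian derivative, existence was established only recently, by Arima~\cite{Ari26}.

We show that the exponent exists almost everywhere for maps with any finite number of non-flat critical points, real or complex (Theorem~\ref{t:existence}).
We also estimate the measure of the set where the derivative is exponentially small (Theorem~\ref{t:moments}), and show that every rational map is weakly backward Lyapunov stable (Corollary~\ref{c:stability}).

\subsection{Existence almost everywhere}
\label{ss:existence}
Let~$X$ be a compact interval, a circle, or the Riemann sphere with the spherical metric.
Denote by~$d \in \{1, 2\}$ its real dimension and by~$m$ its normalized Lebesgue measure.
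For a~$C^1$ map~$f : X \to X$, let~$\Crit(f)$ be the set of zeros of~$Df$, and put
$$ \rho(x) := \min \{ 1, \dist(x, \Crit(f)) \}. $$
Denote by~$\sA$ the class formed by the rational maps of degree at least~$2$, and by the~$C^1$ maps of an interval or a circle for which~$\Crit(f)$ is finite and the following conditions hold.
\begin{itemize}
\item
Each critical point~$c$ has an \emph{order}~$\ell_c > 1$: The quotient~$|Df(x)| / \dist(x, c)^{\ell_c - 1}$ is bounded away from~$0$ and~$+\infty$ near~$c$.
\item
There are~$\alpha$ in~$(0, 1]$ and~$C_0 > 0$ such that for every~$x$ outside~$\Crit(f)$ and every~$y$ with~$\dist(x, y) \le \rho(x)/2$,
\begin{equation}
\label{e:Holder}
\left| \ln \frac{|Df(y)|}{|Df(x)|} \right|
\le
C_0 \left( \frac{\dist(x, y)}{\rho(x)} \right)^{\alpha}.
\end{equation}
\end{itemize}
Rational maps satisfy both conditions.
So does a real map that is~$C^{1 + \alpha}$ away from finitely many critical points, and that near each of them is equal to~$\pm |x|^{\ell_c}$ in~$C^{1 + \alpha}$ charts.
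In particular, $\sA$ contains every non-constant real analytic map of a compact interval or a circle.
Flat critical points, and critical points whose orders on the two sides differ, are not covered.

A cycle is \emph{hyperbolic attracting} if its multiplier has modulus less than~$1$.

\begin{theoalph}
\label{t:existence}
For every~$f$ in~$\sA$, the Lyapunov exponent~$\chi(x)$ exists for $m$\nobreakdash-almost every~$x$.
More precisely, for almost every~$x$ one of the following holds.
\begin{enumerate}[1.]
\item
The orbit of~$x$ converges to a hyperbolic attracting cycle, and~$\chi(x) < 0$ is the exponent of this cycle.
\item
We have~$\chi(x) = 0$.
\item
The measures~$\frac{1}{n} \sum_{k = 0}^{n - 1} \delta_{f^k(x)}$ converge to an ergodic invariant probability measure~$\mu$ that is absolutely continuous with respect to~$m$, and
$$ \chi(x) = \int \ln |Df| \, d\mu > 0. $$
\end{enumerate}
\end{theoalph}

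The closest earlier results concern maps with one critical point.
They are Arima's theorem~\cite[Theorem~1.1]{Ari26} and, for the complex polynomials~$z^k + c$, the theorem of Levin, Przytycki, and Shen that~$\chi$ vanishes almost everywhere on the Julia set~\cite{LevPrzShe16}.
As far as we know, the problem was open for maps with several critical points, even for real cubic polynomials.

The main obstacle is to bound the derivative from below.
With one critical point, the lower exponent of the critical value is nonnegative unless this point is attracted to a hyperbolic attracting cycle~\cite{NowSan98,LevPrzShe16}.
This fails with two critical points, because the orbit of one can approach the other arbitrarily fast, see~\cite[\S6]{PrzRivSmi03}.
The nonnegativity of the exponents of invariant measures~\cite{Prz93} is not enough either, since~$\ln |Df|$ is unbounded from below.

The passage from a positive upper exponent to an absolutely continuous invariant measure was known in several settings.
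Keller proved it for interval maps with negative Schwarzian derivative~\cite{Kel90}.
Under slow recurrence to the critical set, see~\cite{AlvBonVia00,Pin06}.
Building on Burguet's work on surfaces~\cite{Bur24}, Delplanque proved it for real~$C^{\infty}$ maps, and for~$C^r$ maps when the exponent exceeds a threshold depending on~$r$~\cite{Del24}.
We do not use these results.

\subsection{Negative moments of the derivative}
\label{ss:moments}
Denote by~$N(f)$ the set of points whose orbit does not converge to a hyperbolic attracting cycle.
It is compact and forward invariant.
Put
$$ L(f) := \prod_{c \in \Crit(f) \cap N(f)} \ell_c, $$
the empty product being~$1$.
The lower bound in Theorem~\ref{t:existence} comes from the following estimate.

\begin{theoalph}
\label{t:moments}
For every~$f$ in~$\sA$ and every~$t > 0$ such that~$t (L(f) - 1) < d$, we have
$$ \limsup_{n \to + \infty} \frac{1}{n} \ln \int_{N(f)} |Df^n|^{-t} \, dm \le 0. $$
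\end{theoalph}

So for each~$\varepsilon > 0$, the measure of the set of points of~$N(f)$ at which~$|Df^n| \le e^{-\varepsilon n}$ decays exponentially with~$n$.
The range of~$t$ cannot be enlarged in general: For~$f(x) = 1 - 2x^2$ on~$[-1, 1]$ we have~$L(f) = 2$, and~$|Df|^{-1}$ is not integrable.

\subsection{Backward stability}
\label{ss:stability}
A rational map~$f$ is \emph{weakly backward Lyapunov stable} if for every~$\delta > 0$ and~$\varepsilon > 0$ the following holds for all large~$n$: For every~$x$ in the Julia set and every~$j$ in~$\{0, \ldots, n\}$, each connected component of~$f^{-j}(B(x, e^{-\delta n}))$ has diameter at most~$\varepsilon$.
Przytycki introduced this notion in~\cite[Definition~3.1]{Prz18b}, and asked in~\cite[\S6]{Prz18a} whether every rational map has this property.
The Main Lemma in~\S\ref{s:contraction} has the following consequence.

\begin{coroalph}
\label{c:stability}
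Every rational map of degree at least~$2$ is weakly backward Lyapunov stable.
\end{coroalph}

By~\cite[Theorem~3.2]{Prz18b}, it follows that for every rational map the spanning pressure and the tree pressure of~$- t \ln |Df|$ agree for all~$t > 0$.

\subsection{Organization}
\label{ss:organization}
In~\S\ref{s:contraction} we state a lower bound for the size of the iterates of a connected set (Main Lemma) and deduce Corollary~\ref{c:stability}.
In~\S\ref{s:scales} we attach to each orbit a sequence of scales at which the distortion is bounded.
Assuming the Main Lemma, we prove Theorem~\ref{t:moments} in~\S\ref{s:moments} and Theorem~\ref{t:existence} in~\S\ref{s:existence}.

The Main Lemma is proved in~\S\S\ref{s:chains}--\ref{s:proof of the Main Lemma}, which do not depend on~\S\S\ref{s:scales}--\ref{s:existence}.
Its proof develops an argument of Rivera-Letelier~\cite[\S7]{Riv12}, as explained in~\S\ref{s:contraction}.
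Some elementary local estimates are collected in Appendix~\ref{s:local}.

\section{Contraction of connected sets}
\label{s:contraction}
In this section we state the Main Lemma, deduce Corollary~\ref{c:stability}, and fix the setting for the rest of the paper.

\begin{mainlemma}
For every~$f$ in~$\sA$ and every~$\delta > 0$ there is~$C > 0$ such that, for every path connected set~$W$ intersecting~$N(f)$ and every integer~$n \ge 0$,
$$ \diam f^n(W) \ge C e^{- \delta n} (\diam W)^{L(f)}. $$
\end{mainlemma}

For rational maps, Denker, Przytycki, and Urba{\'n}ski proved an inequality of this form with some large~$\delta$ and some exponent~\cite{DenPrzUrb96}.
What matters here is that~$\delta$ is arbitrarily small and that the exponent does not depend on~$\delta$.

We take the main idea from the proof of~\cite[Proposition~7.1]{Riv12}.
There a pull-back is estimated by induction on time, by comparing it with a larger one.
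The larger pull-back meets each critical point at most once, since a second visit would create an attracting cycle.
So the ratio between the two sizes is at worst raised to the power~$1 / \prod \ell_c$.
In~\cite{Riv12} the second visit is excluded thanks to a hypothesis of non-uniform hyperbolicity.
We have no such hypothesis, and second visits do occur.
We enlarge the set just until one occurs.
The absence of an attracting cycle then forces the set to be larger at the second visit than at the first.
This allows us to delete the piece of orbit between the two visits, and to continue the induction with a shorter orbit.

\begin{proof}[Proof of Corollary~\ref{c:stability} assuming the Main Lemma]
Let~$x$ be in the Julia set, let~$j \le n$, and let~$W$ be a connected component of~$f^{-j}(B(x, e^{-\delta n}))$.
Then~$W$ is open and contains a preimage of~$x$, which is in~$N(f)$.
The Main Lemma with~$\delta$ replaced by~$\delta / 2$ gives
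$$ (\diam W)^{L(f)} \le C^{-1} e^{\delta j / 2} \cdot 2 e^{- \delta n} \le 2 C^{-1} e^{- \delta n / 2}. $$
The last quantity tends to~$0$ as~$n \to + \infty$.
\end{proof}

To avoid boundary points, we extend each map~$f$ in~$\sA$ of an interval~$I$ to a map in~$\sA$ of a circle of length~$4 |I|$ containing~$I$.
Near an end point~$a$ of~$I$ we put~$f(a - t) := 2 f(a) - f(a + t)$.
On the remaining arc we use a smooth map with non-degenerate critical points, matching the value and the derivative at two non-critical points.

\emph{From now on~$X$ is a circle or the sphere, $f : X \to X$ is in~$\sA$, and~$N$ is a compact subset of~$N(f)$ such that~$f(N) \subset N$.}
Put
$$ \Crit' := \Crit(f) \cap N
\quad \text{and} \quad
L := \prod_{c \in \Crit'} \ell_c. $$
We prove the Main Lemma and Theorem~\ref{t:moments} with~$N$ and~$L$ in place of~$N(f)$ and~$L(f)$, and we prove that almost every point of~$N$ satisfies alternative~$2$ or~$3$ of Theorem~\ref{t:existence}.
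The results for an interval map follow by taking~$N := N(f|_I)$.

Let~$X_0$ be the complement of the grand orbits of the critical points.
As~$f$ is finite-to-one, $X \setminus X_0$ is countable.
For a point~$x$ and an integer~$k \ge 0$ we write~$x_k := f^k(x)$.

\section{Scales of bounded distortion}
\label{s:scales}
Here we define a ball around each point on which~$f^n$ has bounded distortion (Lemma~\ref{l:distortion}).
We then use these balls to estimate integrals of products along orbits (Lemma~\ref{l:products}).

Fix~$\gamma$ and~$\xi$ in~$(0, 1)$.
For~$x$ in~$X_0$, put~$\sigma_0(x) := \xi$ and
\begin{equation}
\label{e:recursion}
\sigma_{k + 1}(x)
:=
\min \left\{ \xi, e^{-\gamma} |Df(x_k)| \min \{ \sigma_k(x), \rho(x_k) \} \right\}.
\end{equation}
By induction, for~$n \ge 1$,
\begin{equation}
\label{e:closed form}
\sigma_n(x)
=
\min \left\{ \xi, \min_{0 \le k < n} e^{-\gamma (n - k)} |Df^{n - k}(x_k)| \min \{ \xi, \rho(x_k) \} \right\}.
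\end{equation}
Put~$w_n(x) := \sigma_n(x) / |Df^n(x)|$.
For~$0 \le k < n$ we have
\begin{equation}
\label{e:backward contraction}
w_n(x) |Df^k(x)| \le e^{-\gamma (n - k)} \min \{ \xi, \rho(x_k) \}.
\end{equation}
In particular, $w_n(x) \le e^{-\gamma n} \xi$ for all~$n \ge 0$.
We call~$n \ge 0$ a \emph{hyperbolic time} of~$x$ if~$\sigma_n(x) = \xi$; this is a variant of the notion used in~\cite{AlvBonVia00}.
At such a time,
\begin{equation}
\label{e:hyperbolic time}
|Df^n(x)| = \xi / w_n(x) \ge e^{\gamma n}.
\end{equation}

\begin{lemm}
\label{l:distortion}
There are~$\beta$ in~$(0, 1/4)$ and~$C_1 > 0$, depending on~$\gamma$ but not on~$\xi$, such that for every~$x$ in~$X_0$ and every~$n \ge 0$ the ball~$V_n(x) := B(x, \beta w_n(x))$ has the following properties.
\begin{enumerate}[1.]
\item
On~$V_n(x)$ the map~$f^n$ is injective and~$1/2 \le |Df^n| / |Df^n(x)| \le 2$.
Moreover,
$$ B(x_n, \beta \sigma_n(x) / 2) \subset f^n(V_n(x)) \subset B(x_n, 2 \beta \sigma_n(x)). $$
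\item
For~$y$ in~$V_n(x) \cap X_0$, the quotients~$\sigma_n(y) / \sigma_n(x)$ and~$w_n(y) / w_n(x)$ are in~$[1/2, 2]$, and for~$0 \le k < n$,
$$ \max \left\{ \dist(x_k, y_k), \left| \ln \frac{\rho(y_k)}{\rho(x_k)} \right|, \left| \ln \frac{\sigma_k(y)}{\sigma_k(x)} \right| \right\}
\le
e^{- \alpha \gamma (n - k)}. $$
\item
For every measurable function~$\psi \ge 0$,
$$ \frac{1}{m(V_n(x))} \int_{V_n(x)} \psi \circ f^n \, dm
\le
\frac{C_1}{\sigma_n(x)^{d}} \int_{B(x_n, \sigma_n(x))} \psi \, dm. $$
\end{enumerate}
\end{lemm}
\begin{proof}
Let~$\beta_1 < 1/2$ be given by part~$1$ of Lemma~\ref{l:local} with~$\varepsilon = 1$.
Choose~$\beta$ in~$(0, \beta_1 / 2)$ such that balls of radius at most~$2 \beta$ are convex and
$$ (C_0 + 2) (2 \beta)^{\alpha} / (e^{\alpha \gamma} - 1) \le 1/4. $$
We show by induction on~$k$ in~$\{0, \ldots, n\}$ that for every~$y$ in~$V_n(x)$,
\begin{equation}
\label{e:shadowing}
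\dist(x_k, y_k) < 2 \beta w_n(x) |Df^k(x)|.
\end{equation}
Suppose this holds for all indices~$j < k$.
By~\eqref{e:backward contraction}, the numbers~$u_j := \dist(x_j, y_j) / \rho(x_j)$ satisfy~$u_j \le 2 \beta e^{-\gamma (n - j)}$ for~$j < k$.
Therefore
\begin{equation}
\label{e:summable}
(C_0 + 2) \sum_{j < k} u_j^{\alpha} \le \frac{1}{4} e^{- \alpha \gamma (n - k)}.
\end{equation}
By~\eqref{e:Holder}, on~$V_n(x)$ we have~$e^{-1/4} \le |Df^k| / |Df^k(x)| \le e^{1/4}$.
The mean value inequality gives~\eqref{e:shadowing} for~$k$.

For~$k < n$ the set~$f^k(V_n(x))$ is contained in~$B(x_k, \beta_1 \rho(x_k))$, where~$f$ is injective.
So~$f^n$ is injective on~$V_n(x)$.
A geodesic segment starting at~$x_n$ of length less than~$\beta \sigma_n(x) / 2$ lifts to a path starting at~$x$ of length less than~$\beta w_n(x)$.
Together with~\eqref{e:shadowing}, this proves part~$1$.
Part~$3$ follows by a change of variables, since the Jacobian of~$f^n$ is~$|Df^n|^d$ and~$m(V_n(x))$ is comparable to~$(\beta w_n(x))^d$.

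For part~$2$, note that~$|\ln (\rho(y_j) / \rho(x_j))| \le 2 u_j$ for~$j < n$.
So for~$k \le n$, replacing~$x$ by~$y$ changes the logarithm of each term in the expression~\eqref{e:closed form} for~$\sigma_k$ by at most the left side of~\eqref{e:summable}.
All the assertions of part~$2$ follow.
\end{proof}

\begin{lemm}
\label{l:products}
Let~$E$ be a finite set of nonnegative integers, let~$(\varphi_k)_{k \in E}$ be positive measurable functions on~$X_0$, and let~$a, b > 0$.
Suppose that for every~$n$ in~$E$ and every~$x$ in~$X_0$ the following conditions hold.
\begin{enumerate}[1.]
\item
The average of~$\varphi_n$ over~$V_n(x)$ is at most~$a$.
\item
The function~$\Phi_n := \prod_{k \in E, k < n} \varphi_k$ satisfies~$\Phi_n \le b \Phi_n(x)$ on~$V_n(x) \cap X_0$.
\end{enumerate}
Then~$\int \prod_{k \in E} \varphi_k \, dm \le (16 a b)^{\# E}$.
\end{lemm}
\begin{proof}
Let~$n$ be in~$E$ and~$y$ in~$X_0$, and put~$B := B(y, \beta w_n(y) / 2)$.
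By part~$2$ of Lemma~\ref{l:distortion}, for every~$x$ in~$B \cap X_0$ the ball~$V_n(x)$ contains~$y$ and its radius is at most~$4$ times that of~$B$.
Thus~$m(V_n(x)) \le 16 m(B)$, and
$$ \int_{\{ x : y \in V_n(x) \}} \frac{dm(x)}{m(V_n(x))} \ge \frac{1}{16}. $$
By Fubini's theorem and our hypotheses,
$$ \int \Phi_n \varphi_n \, dm
\le
16 \int \left( \frac{1}{m(V_n(x))} \int_{V_n(x)} \Phi_n \varphi_n \, dm \right) dm(x)
\le
16 a b \int \Phi_n \, dm. $$
The lemma follows by applying this to the elements of~$E$ in decreasing order.
\end{proof}

\section{Proof of Theorem~\ref{t:moments}}
\label{s:moments}
We first show that the loss of scale caused by the critical points is small on average (Lemma~\ref{l:loss}).
The Main Lemma then turns this into a lower bound for the derivative.

For~$x$ in~$X_0$, put
$$ \pi_k(x) := \max \{ 1, \sigma_k(x) / \rho(x_k) \}
\quad \text{and} \quad
P_n(x) := \prod_{k = 0}^{n - 1} \pi_k(x). $$
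By~\eqref{e:recursion}, if~$k + 1$ is not a hyperbolic time of~$x$, then
\begin{equation}
\label{e:one step}
w_{k + 1}(x) = e^{-\gamma} w_k(x) / \pi_k(x).
\end{equation}

\begin{lemm}
\label{l:loss}
For every~$\gamma$ in~$(0, 1)$ and~$s$ in~$(0, d)$ there are~$\xi$ in~$(0, 1)$ and~$C > 0$ such that for all~$n \ge 0$,
$$ \int_N P_n^s \, dm \le C e^{\gamma n}. $$
\end{lemm}
\begin{proof}
We apply Lemma~\ref{l:products} with~$\varphi_k := \pi_k^s$.
Since~$s < d$, there is~$C_2 > 0$ such that the integral of~$\rho^{-s}$ over each ball of radius~$r \le 1$ is at most~$C_2 r^{d - s}$.
On~$V_n(x) \cap X_0$ we have~$\varphi_n \le 1 + (2 \sigma_n(x))^s \rho^{-s} \circ f^n$.
So by part~$3$ of Lemma~\ref{l:distortion}, the first condition of Lemma~\ref{l:products} holds with~$a := 1 + 4 C_1 C_2$.
By part~$2$ of Lemma~\ref{l:distortion}, the second condition holds with~$b := \exp(4 / (\alpha \gamma))$.
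Thus the number~$q := 16 a b$ does not depend on~$\xi$, and for every finite set~$E$,
\begin{equation}
\label{e:fixed times}
\int \prod_{k \in E} \pi_k^s \, dm \le q^{\# E}.
\end{equation}

Choose~$\theta$ in~$(0, 1)$ such that~$\theta^{-\theta} e^{q \theta} \le e^{\gamma}$.
If~$\pi_k(x) > 1$, then~$\rho(x_k) < \xi$.
By part~$3$ of Lemma~\ref{l:local} we can choose~$\xi$ so that, for all large~$n$ and all~$x$ in~$N \cap X_0$, this happens for at most~$\theta n$ values of~$k < n$.
Summing~\eqref{e:fixed times} over the subsets~$E$ of~$\{0, \ldots, n - 1\}$ with at most~$\theta n$ elements, we obtain for all large~$n$,
$$ \int_N P_n^s \, dm
\le
\sum_{j \le \theta n} \binom{n}{j} q^j
\le
\theta^{- \theta n} (1 + q \theta)^n
\le
e^{\gamma n}. $$
For the remaining values of~$n$ the integral is finite by~\eqref{e:fixed times}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:moments} assuming the Main Lemma]
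Fix~$s$ in~$(0, d)$ with~$s \ge t (L - 1)$.
Let~$\gamma$ be in~$(0, 1)$, and let~$\xi$ be given by Lemma~\ref{l:loss}.

Given~$x$ in~$N \cap X_0$ and~$n \ge 0$, let~$k$ be the largest hyperbolic time of~$x$ in~$\{0, \ldots, n\}$.
By~\eqref{e:recursion} we have~$\sigma_j(x_k) = \sigma_{k + j}(x)$ for all~$j \ge 0$.
So by~\eqref{e:one step},
$$ w := w_{n - k}(x_k) \ge \xi e^{-\gamma n} / P_n(x). $$
The ball~$V_{n - k}(x_k)$ intersects~$N$ and has diameter at least~$\beta w$.
By part~$1$ of Lemma~\ref{l:distortion}, its image by~$f^{n - k}$ has diameter at most~$4 \beta w |Df^{n - k}(x_k)|$.
The Main Lemma with~$\delta = \gamma$ gives
$$ |Df^{n - k}(x_k)|
\ge
\frac{C}{4} e^{-\gamma n} (\beta w)^{L - 1}
\ge
C' e^{- L \gamma n} P_n(x)^{-(L - 1)}, $$
where~$C' > 0$ is independent of~$x$ and~$n$.
By~\eqref{e:hyperbolic time} we have~$|Df^k(x)| \ge 1$, and therefore
$$ |Df^n(x)|^{-t} \le (C')^{-t} e^{t L \gamma n} P_n(x)^s. $$
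By Lemma~\ref{l:loss}, the upper limit in the theorem is at most~$(t L + 1) \gamma$.
Since~$\gamma$ is arbitrary, this proves the theorem.
\end{proof}

\section{Proof of Theorem~\ref{t:existence}}
\label{s:existence}
We treat separately the points whose hyperbolic times have positive upper density (Proposition~\ref{p:positive}).
At almost all the other points of~$N$, the estimates of the previous section force the exponent to vanish.

\begin{prop}
\label{p:positive}
Fix~$\gamma$ and~$\xi$ in~$(0, 1)$, and let~$H$ be the set of points of~$N \cap X_0$ whose hyperbolic times have positive upper density.
Then almost every point of~$H$ satisfies alternative~$3$ of Theorem~\ref{t:existence}.
\end{prop}
\begin{proof}
In part~$1$ we show that a typical orbit, sampled at its hyperbolic times, has absolutely continuous limit distributions.
In part~$2$ we divide~$H$ into finitely many ergodic pieces by a standard density point argument, as in~\cite{AlvBonVia00}.
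In part~$3$ we find an invariant measure on each piece.

\partn{1}
For~$x$ in~$X_0$ and~$n \ge 1$, put
$$ \nu_{x, n} := \frac{1}{n} \sum_{k < n, \, \sigma_k(x) = \xi} \delta_{x_k}. $$
We prove that for almost every~$x$, every weak* accumulation point of~$(\nu_{x, n})_{n \ge 1}$ is absolutely continuous.

Let~$Q$ be a closed ball of positive radius.
Let~$\psi$ be a positive Lipschitz function such that~$\psi \ge 1$ on~$Q$ and~$\int \psi \, dm \le 2 m(Q)$, and put
$$ \varphi_k(x) := \psi(x_k) (\sigma_k(x) / \xi)^d. $$
By parts~$2$ and~$3$ of Lemma~\ref{l:distortion}, the first condition of Lemma~\ref{l:products} holds with~$a := 8 C_1 \xi^{-d} m(Q)$.
As~$\ln \psi$ is Lipschitz, part~$2$ of Lemma~\ref{l:distortion} gives an integer~$M \ge 1$ such that the second condition holds with~$b := 2$, whenever the elements of~$E$ are congruent modulo~$M$.
Put~$q := 32 a$ and
$$ G_k := \{ x \in X_0 : \sigma_k(x) = \xi, x_k \in Q \}. $$
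Since~$\varphi_k \ge 1$ on~$G_k$, for each such~$E$ we have~$m \left( \bigcap_{k \in E} G_k \right) \le q^{\# E}$.

Consider the first~$n$ nonnegative integers in a given class modulo~$M$, and put~$r := \lceil 6 q n \rceil$.
The set of points that are in~$G_k$ for at least~$r$ of these integers has measure at most
$$ \binom{n}{r} q^r \le \left( \frac{e n q}{r} \right)^r \le 2^{-r}. $$
This is summable in~$n$.
By the Borel--Cantelli lemma, for almost every~$x$,
$$ \limsup_{n \to + \infty} \nu_{x, n}(Q) \le 6 q = C_3 m(Q), $$
where~$C_3$ does not depend on~$Q$.
For almost every~$x$ this holds for all the balls with rational radius and center in a fixed countable dense set.
A null set can be covered by the interiors of such balls with arbitrarily small total measure.
This proves the assertion.

\partn{2}
Call a Borel subset~$S$ of~$X_0$ \emph{invariant} if~$f^{-1}(S) = S$.
Let~$x$ be a Lebesgue density point of an invariant set~$S$, with~$x$ in~$H$.
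For each hyperbolic time~$n$ of~$x$, part~$1$ of Lemma~\ref{l:distortion} and~\eqref{e:hyperbolic time} give
$$ m \left( B(x_n, \beta \xi / 2) \setminus S \right)
\le
\left( \frac{2 \xi}{w_n(x)} \right)^d m(V_n(x) \setminus S). $$
The right side is at most a constant times~$m(V_n(x) \setminus S) / m(V_n(x))$, so it tends to~$0$.
Denoting by~$Y(x)$ the set of accumulation points of the orbit of~$x$ along its hyperbolic times, we obtain
\begin{equation}
\label{e:full balls}
m \left( B(y, \beta \xi / 2) \setminus S \right) = 0
\quad \text{for every } y \in Y(x).
\end{equation}

By~\eqref{e:closed form} we have~$\sigma_{n - 1}(f(x)) \ge \sigma_n(x)$, so~$f(H) \subset H$.
Hence the set~$\hH := \bigcup_{k \ge 0} f^{-k}(H)$ is invariant.
Preimages of null sets are null, so every invariant subset of~$\hH$ of positive measure intersects~$H$ in a set of positive measure.
By~\eqref{e:full balls}, its measure is at least that of a ball of radius~$\beta \xi / 2$.
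So, up to a null set, $\hH$ is a finite union of invariant sets of positive measure, none of which splits into two invariant sets of positive measure.

\partn{3}
Let~$S$ be one of these sets.
Choose a density point~$x$ of~$S$ in~$S \cap H$ for which the assertion of part~$1$ holds.
Choose a sequence of integers~$n$ along which~$\nu_{x, n}$ converges to a non-zero measure~$\nu$, and~$\frac{1}{n} \sum_{k < n} \delta_{x_k}$ converges to an invariant measure~$\mu_0$.
Then~$\nu \le \mu_0$, and~$\nu$ is absolutely continuous and supported on~$Y(x)$.
By~\eqref{e:full balls}, $\nu(S) > 0$.

Let~$\mu_1$ be the absolutely continuous part of~$\mu_0$, so that~$\nu \le \mu_1$.
The measure~$f_* \mu_1$ is absolutely continuous and at most~$\mu_0$.
So it is at most~$\mu_1$, and comparing total masses we get~$f_* \mu_1 = \mu_1$.
Let~$\mu$ be the normalized restriction of~$\mu_1$ to~$S$.
It is invariant and absolutely continuous, and it is ergodic by the choice of~$S$.

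Consider the set of points of~$S$ whose time averages converge to~$\mu$ and whose Lyapunov exponent exists and is equal to~$\int \ln |Df| \, d\mu$.
This set is invariant.
It has full~$\mu$-measure by the ergodic theorem, which applies because~$\ln |Df|$ is bounded from above.
So it has positive Lebesgue measure, and hence full Lebesgue measure in~$S$.
In particular it intersects~$H$, and~\eqref{e:hyperbolic time} shows that~$\int \ln |Df| \, d\mu \ge \gamma > 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:existence} assuming the Main Lemma]
Every point of~$X_0 \setminus N(f)$ satisfies alternative~$1$, because~$\ln |Df|$ is continuous as a function with values in~$[-\infty, +\infty)$.
So we only need to consider points of~$N$.
By Theorem~\ref{t:moments}, Markov's inequality, and the Borel--Cantelli lemma, for almost every~$x$ in~$N$ we have
\begin{equation}
\label{e:lower exponent}
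\liminf_{n \to + \infty} \frac{1}{n} \ln |Df^n(x)| \ge 0.
\end{equation}

Let~$\gamma$ be in~$(0, 1)$, and let~$\xi$ be given by Lemma~\ref{l:loss} with~$s = 1/2$.
In the same way, for almost every~$x$ in~$N$ we have~$P_n(x) \le e^{4 \gamma n}$ for all large~$n$.
Put~$R := \max \{ 1, \sup |Df| \}$, and let~$h_n(x)$ be the number of hyperbolic times of~$x$ in~$\{1, \ldots, n\}$.
If~$k + 1$ is a hyperbolic time, then~$w_{k + 1}(x) = \xi / |Df^{k + 1}(x)| \ge w_k(x) / R$.
Combining this with~\eqref{e:one step}, we get
$$ |Df^n(x)| \le \xi / w_n(x) \le e^{\gamma n} R^{h_n(x)} P_n(x). $$
By Proposition~\ref{p:positive}, for almost every~$x$ in~$N$ that does not satisfy alternative~$3$ we have~$h_n(x) / n \to 0$, and therefore
$$ \limsup_{n \to + \infty} \frac{1}{n} \ln |Df^n(x)| \le 5 \gamma. $$
Letting~$\gamma \to 0$ along a sequence and using~\eqref{e:lower exponent}, we conclude that~$\chi(x) = 0$ for almost every such~$x$.
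\end{proof}

\section{Chains}
\label{s:chains}
This section contains the core of the proof of the Main Lemma.
We replace the iterates of a set by a sequence of balls, each one mapped well inside the next.
Their centers need not form an orbit, so we are free to delete some of them.
The goal is a version of the Main Lemma for such sequences (Proposition~\ref{p:chains}).

Let~$K$ and~$\eta_0$ be given by part~$2$ of Lemma~\ref{l:local}.
Let~$\ell_{\max}$ be the largest order of a point of~$\Crit'$, or~$1$ if there is none, and put
$$ A := 2 K \cdot 4^{\ell_{\max}} \ge 8 K. $$
Fix~$\varepsilon$ in~$(0, \ln 2)$ and~$\eta_1$ in~$(0, \eta_0)$.
Put~$\eta := \beta_{\varepsilon} \eta_1$, where~$\beta_{\varepsilon}$ is given by part~$1$ of Lemma~\ref{l:local}.
For~$z$ in~$N$ and~$r > 0$, define
$$ \Lambda(z, r)
:=
\begin{cases}
A \max \{ r, \dist(z, c) \}^{\ell_c - 1} & \text{if } z \in B(c, \eta_1) \text{ with } c \in \Crit'; \\
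e^{2 \varepsilon} |Df(z)| & \text{if } \rho(z) \ge \eta_1.
\end{cases} $$
By the choice of~$\eta_0$, exactly one of these cases occurs.
The function~$\Lambda(z, \cdot)$ is positive, continuous, and non-decreasing.
By Lemma~\ref{l:local}, for~$r \le \eta$ we have
\begin{equation}
\label{e:model bound}
|Df| \le e^{-\varepsilon} \Lambda(z, r)
\quad \text{on } \oB(z, r).
\end{equation}

A \emph{chain} of length~$n \ge 0$ is a sequence~$(z_j, r_j)_{j = 0}^n$ in~$N \times (0, \eta]$ such that for every~$j < n$,
\begin{equation}
\label{e:chain}
2 \dist(f(z_j), z_{j + 1}) + r_j \Lambda(z_j, r_j) \le r_{j + 1}.
\end{equation}
Its \emph{ratio} is~$r_n / r_0^L$.
An index~$j$ is \emph{full} if~$r_j = \eta$.
An index~$j < n$ is a \emph{visit} to a point~$c$ of~$\Crit'$ if~$\dist(z_j, c) \le r_j$; in that case~$\Lambda(z_j, r_j) = A r_j^{\ell_c - 1}$.

Put~$B_j := \oB(z_j, r_j)$.
By~\eqref{e:model bound}, \eqref{e:chain}, and the inequality~$e^{-\varepsilon} \ge 1/2$, for every~$j < n$ we have
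\begin{equation}
\label{e:nested}
f(B_j) \subset \oB(z_{j + 1}, e^{-\varepsilon} r_{j + 1})
\quad \text{and} \quad
\sup_{B_j} |Df| \le e^{-\varepsilon} r_{j + 1} / r_j.
\end{equation}

\begin{prop}
\label{p:chains}
There is~$C_4 > 0$ such that the ratio of every chain is at least~$C_4$.
\end{prop}

The proof is given after three lemmas.
The first two rely on the following observation.
Suppose an iterate of~$f$ maps a convex closed ball into itself, with derivative of norm less than~$1$ on this ball.
Then the whole ball is attracted to a hyperbolic attracting cycle, so it is disjoint from~$N$.

\begin{lemm}
\label{l:full}
There is an integer~$q_0$ such that every chain has fewer than~$q_0$ full indices.
\end{lemm}
\begin{proof}
Choose~$q_0$ so that among any~$q_0$ points of~$X$ there are two at distance at most~$(1 - e^{-\varepsilon}) \eta$.
A chain with~$q_0$ full indices would have two, $i < j$, with~$\dist(z_i, z_j) \le (1 - e^{-\varepsilon}) \eta$.
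By~\eqref{e:nested} we would have
$$ f^{j - i}(B_i) \subset \oB(z_j, e^{-\varepsilon} \eta) \subset B_i, $$
and~$|Df^{j - i}| \le e^{-\varepsilon}$ on~$B_i$.
This is impossible, since~$z_i$ is in~$N$.
\end{proof}

\begin{lemm}
\label{l:shortcut}
Let~$i < j$ be two visits of a chain to the same critical point.
Then the sequence obtained by deleting the terms of indices~$i + 1, \ldots, j$ is a chain.
\end{lemm}
\begin{proof}
Let~$c$ be the critical point and put~$\ell := \ell_c$.
We first show that~$r_j \ge 2 r_i$.
Suppose not.
Then the ball~$D := \oB(c, 4 r_i)$ contains~$B_j$.
On~$D$ we have~$|Df| \le K (4 r_i)^{\ell - 1}$, and every point of~$D$ is within distance~$5 r_i$ of~$z_i$.
So by the definition of~$A$ and~\eqref{e:chain},
$$ f(D) \subset \oB(f(z_i), A r_i^{\ell}) \subset B_{i + 1}. $$
By~\eqref{e:nested} it follows that~$f^{j - i}(D) \subset B_j \subset D$, and that on~$D$,
$$ |Df^{j - i}|
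\le
K (4 r_i)^{\ell - 1} \frac{r_j}{r_{i + 1}}
\le
K (4 r_i)^{\ell - 1} \frac{2 r_i}{A r_i^{\ell}}
\le
\frac{1}{4}. $$
This is impossible, since~$z_i$ is in~$D \cap N$.

Thus~$r_i \le r_j / 2$, and both~$z_i$ and~$z_j$ are in~$\oB(c, r_j)$.
It follows that~$\dist(f(z_i), f(z_j)) \le 2 K r_j^{\ell}$.
Using~$A \ge 8 K$, and then~\eqref{e:chain} for the index~$j$, we obtain
\begin{align*}
2 \dist(f(z_i), z_{j + 1}) + A r_i^{\ell}
& \le
2 \dist(f(z_j), z_{j + 1}) + 4 K r_j^{\ell} + \frac{A}{2} r_j^{\ell}
\\ & \le
2 \dist(f(z_j), z_{j + 1}) + A r_j^{\ell}
\le
r_{j + 1}.
\end{align*}
This is the only new instance of~\eqref{e:chain} that has to be checked.
\end{proof}

\begin{lemm}
\label{l:enlargement}
For every chain~$(z_j, r_j)_{j = 0}^n$ there is a chain~$(z_j', r_j')_{j = 0}^{n'}$ with a full index, such that~$z_0' = z_0$ and~$r_0' \ge r_0$, and whose ratio is at most~$r_n / r_0^L$.
In particular,
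\begin{equation}
\label{e:last radius}
r_{n'}' \le \eta^L r_n / r_0^L.
\end{equation}
\end{lemm}
\begin{proof}
We use induction on~$n$.
For~$t \ge 1$ put~$r_0(t) := t r_0$, and for~$j < n$ put
$$ r_{j + 1}(t)
:=
r_{j + 1} \cdot \frac{r_j(t) \Lambda(z_j, r_j(t))}{r_j \Lambda(z_j, r_j)}. $$
Each function~$r_j(t)$ is continuous and increasing, and~$r_j(1) = r_j$.
Multiplying~\eqref{e:chain} by~$r_{j + 1}(t) / r_{j + 1} \ge 1$, we see that~$(z_j, r_j(t))_{j = 0}^n$ is a chain as long as all its radii are at most~$\eta$.
Let~$t_*$ be the least~$t \ge 1$ for which this chain has a full index, or two visits to the same critical point.
It exists because both conditions are closed and~$r_0(t)$ is unbounded.

Let~$t$ be in~$[1, t_*)$.
If~$j < n$ is not a visit of the chain with parameter~$t$, then~$\Lambda(z_j, r_j(t)) = \Lambda(z_j, r_j)$, so
$$ r_{j + 1}(t) / r_{j + 1} = r_j(t) / r_j. $$
If it is a visit to~$c$, then
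$$ r_{j + 1}(t) / r_{j + 1} \le (r_j(t) / r_j)^{\ell_c}. $$
Each critical point is visited at most once, so~$r_n(t) \le t^L r_n$.
This inequality also holds for~$t = t_*$, by continuity if~$t_* > 1$ and trivially if~$t_* = 1$.
Hence the ratio of the chain with parameter~$t_*$ is at most~$r_n / r_0^L$.

If this chain has a full index we are done; this is always the case when~$n = 0$.
Otherwise it has two visits to the same critical point.
Lemma~\ref{l:shortcut} then gives a shorter chain with the same first and last terms, to which the induction hypothesis applies.
Finally, \eqref{e:last radius} holds because~$r_0' \le \eta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:chains}]
Choose~$b$ in~$(0, \eta]$ such that~$\eta \Lambda(z, \eta) \ge b$ for all~$z$ in~$N$.
In a chain, the radius following a full index is at least~$b$.

Suppose a chain~$(z_j, r_j)_{j = 0}^n$ has a full index and satisfies~$r_n < \eta$.
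Let~$k < n$ be its last full index.
Apply Lemma~\ref{l:enlargement} to~$(z_j, r_j)_{j = k + 1}^n$, and append the result to~$(z_j, r_j)_{j = 0}^k$.
We obtain a chain, because~$z_{k + 1}$ is unchanged and~$r_{k + 1}$ has not decreased.
It has more full indices than the original one, and by~\eqref{e:last radius} its last radius is at most~$(\eta / b)^L r_n$.

Now take any chain, and let~$\theta$ be its ratio.
By Lemma~\ref{l:enlargement} there is a chain with a full index whose last radius is at most~$\eta^L \theta$.
Repeat the operation above as long as the last radius is less than~$\eta$.
By Lemma~\ref{l:full}, this stops after fewer than~$q_0$ steps.
Therefore
$$ \eta \le (\eta / b)^{L q_0} \eta^L \theta, $$
which proves the proposition.
\end{proof}

\section{Proof of the Main Lemma}
\label{s:proof of the Main Lemma}
It remains to compare the iterates of a path with a chain.
We do this in part~$1$ for paths whose iterates stay small, and we reduce to this case in part~$2$.

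\begin{proof}[Proof of the Main Lemma]
Given~$\delta > 0$, choose~$\varepsilon$ in~$(0, \ln 2)$ and~$\theta > 0$ such that
$$ L (3 \varepsilon + \theta \ln (A K)) \le \delta. $$
By part~$3$ of Lemma~\ref{l:local} there is~$\eta_1$ in~$(0, \eta_0)$ such that, for every~$z$ in~$N$ and every~$n$, we have~$\rho(f^j(z)) < \eta_1$ for at most~$\theta n + \# \Crit'$ values of~$j < n$.
We use the notation of~\S\ref{s:chains} with these choices of~$\varepsilon$ and~$\eta_1$.

\partn{1}
Let~$\Gamma$ be a non-constant path starting at a point~$z$ of~$N$.
Put~$z_j := f^j(z)$ and~$D_j := \diam f^j(\Gamma)$, and suppose that~$D_j \le \eta$ for all~$j \le n$.
Put~$\kappa_j := A K$ if~$\rho(z_j) < \eta_1$, and~$\kappa_j := e^{3 \varepsilon}$ otherwise.
For~$j < n$ we have
$$ D_j \Lambda(z_j, D_j) \le \kappa_j D_{j + 1}, $$
by part~$2$ of Lemma~\ref{l:local} in the first case and by part~$1$ of that lemma in the second.
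Put~$r_j := D_j / (\kappa_j \cdots \kappa_{n - 1})$, so that~$r_n = D_n$.
Since~$r_j \le D_j$, for~$j < n$ we have
$$ r_j \Lambda(z_j, r_j)
\le
\frac{D_j \Lambda(z_j, D_j)}{\kappa_j \cdots \kappa_{n - 1}}
\le
r_{j + 1}. $$
So~$(z_j, r_j)_{j = 0}^n$ is a chain.
By Proposition~\ref{p:chains} and our choice of constants,
\begin{equation}
\label{e:small paths}
D_n
\ge
C_4 (\kappa_0 \cdots \kappa_{n - 1})^{-L} D_0^L
\ge
C_5 e^{- \delta n} D_0^L,
\end{equation}
where~$C_5 := C_4 (A K)^{- L \# \Crit'}$.

\partn{2}
Let~$W$ be a path connected set containing a point~$z$ of~$N$.
We can assume~$W \neq \{ z \}$.
Choose a path~$\Gamma$ in~$W$ starting at~$z$, with~$\diam \Gamma \ge (\diam W) / 3$.
If~$\diam f^j(\Gamma) \le \eta$ for all~$j \le n$, then the desired inequality follows from~\eqref{e:small paths}.

Otherwise, by continuity there is an initial subpath~$\Gamma'$ of~$\Gamma$ such that the maximum of~$\diam f^j(\Gamma')$ over~$j \le n$ is equal to~$\eta$.
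Let~$j$ attain this maximum.
Applying~\eqref{e:small paths} to~$f^j(\Gamma')$, with~$n$ replaced by~$n - j$, we get
$$ \diam f^n(W)
\ge
C_5 e^{- \delta n} \eta^L
\ge
C_5 (\eta / \diam X)^L e^{- \delta n} (\diam W)^L. $$
This proves the Main Lemma.
\end{proof}

\appendix
\section{Local properties}
\label{s:local}
The following elementary facts are stated in the setting fixed at the end of~\S\ref{s:contraction}.

\begin{lemm}
\label{l:local}
\mbox{}
\begin{enumerate}[1.]
\item
For every~$\varepsilon > 0$ there is~$\beta_{\varepsilon}$ in~$(0, 1/2)$ such that, for every~$y$ outside~$\Crit(f)$ and all distinct~$u$ and~$v$ in~$\oB(y, \beta_{\varepsilon} \rho(y))$,
$$ e^{-\varepsilon} \le \frac{\dist(f(u), f(v))}{|Df(y)| \dist(u, v)} \le e^{\varepsilon}. $$
\item
There are~$K \ge 1$ and~$\eta_0$ in~$(0, 1/4)$ with the following properties.
Balls of radius at most~$4 \eta_0$ are convex.
The balls~$\oB(c, 4 \eta_0)$, for~$c$ in~$\Crit(f)$, are pairwise disjoint, and they are disjoint from~$N$ when~$c$ is not in~$\Crit'$.
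For each critical point~$c$ we have
$$ |Df(y)| \le K \dist(y, c)^{\ell_c - 1}
\quad \text{for } y \in \oB(c, 4 \eta_0). $$
Finally, for every connected subset~$W$ of~$B(c, 2 \eta_0)$ and every~$z$ in~$W$,
$$ \diam f(W) \ge K^{-1} (\diam W) \max \{ \diam W, \dist(z, c) \}^{\ell_c - 1}. $$
\item
For every~$\theta > 0$, every sufficiently small~$\xi > 0$, every~$x$ in~$N$, and every~$n \ge 0$,
$$ \# \{ k : 0 \le k < n, \rho(f^k(x)) < \xi \} \le \theta n + \# \Crit'. $$
\end{enumerate}
\end{lemm}
\begin{proof}
For a circle map, part~$1$ follows from~\eqref{e:Holder} and the mean value theorem.
A rational map is a power map in suitable charts at each critical point.
So it is univalent on a ball around~$y$ whose radius is a fixed multiple of~$\rho(y)$, and part~$1$ follows from the Koebe distortion theorem.

In part~$2$ only the last inequality needs a proof.
Put~$D := \diam W$ and~$R := \max \{ D, \dist(z, c) \}$, and assume~$D > 0$.
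There is~$y$ in~$W$ with~$\rho(y) = \dist(y, c) \ge R / 3$.
Since~$W$ is connected, it contains a point~$y'$ with~$\dist(y, y') = \beta_1 D / 3 \le \beta_1 \rho(y)$.
By part~$1$,
$$ \diam f(W) \ge e^{-1} |Df(y)| \beta_1 D / 3. $$
The inequality follows, since~$|Df(y)|$ is at least a constant times~$R^{\ell_c - 1}$.

For part~$3$, note that no point of~$\Crit'$ is periodic, because a cycle containing a critical point is hyperbolic attracting.
Let~$M \ge 1$ be an integer with~$M \ge \# \Crit' / \theta$.
If~$\xi$ is small, then for each~$c$ in~$\Crit'$ the ball~$B(c, \xi)$ is disjoint from its first~$M$ iterates.
So an orbit meets this ball at most~$n / M + 1$ times in~$n$ steps.
For small~$\xi$, the balls of radius~$\xi$ around the other critical points are disjoint from~$N$.
\end{proof}

\end{document}
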